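\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\blow}{\overline{\mathbb{CP}}{}^2}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\tb}{tb}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title[Stein surfaces and sets of primes]{Continuum many diffeomorphism types\\ of Stein surfaces in each topological isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove that every Stein surface is homeomorphic to continuum many Stein surfaces, no two of which are diffeomorphic. The result holds in an ambient form. Let $U$ be an open subset of an arbitrary complex surface. If $U$ is topologically isotopic to one Stein open subset, then it is topologically isotopic to Stein open subsets of continuum many diffeomorphism types. We call this the Stein Multiplicity Theorem, or SMT (Theorem~\ref{smt}). R.E.~Gompf proved it for open subsets of $\C^2$, and in~\cite{G09} he stated the expectation that such uncountability should be typical in any complex surface. The SMT confirms this, with no exceptions.

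Our conventions are as follows. Unless otherwise stated, manifolds are smooth, oriented, nonempty and connected, and embeddings of codimension $0$ preserve orientation. The \emph{mirror} $\ov X$ is $X$ with its orientation reversed. A \emph{$2$-handlebody} is a possibly infinite $4$-dimensional handlebody with all indices $\le2$. A \emph{topological isotopy} is a homotopy through topological embeddings; it need not be ambient. An isotopy of an open set means an isotopy of its inclusion map. We write $I=[-1,1]$.

Y.~Eliashberg~\cite{E90} characterized Stein manifolds by their handle decompositions. Gompf combined this with the work of M.H.~Freedman~\cite{F}, and showed that an open subset of a complex surface is topologically isotopic to a Stein open subset exactly when it is homeomorphic to the interior of a $2$-handlebody~\cite{G98,G05,G23}. His construction usually changes the smooth structure, which raises the question of how many smooth structures occur.

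Two methods have given partial answers. The first uses minimal genera of embedded surfaces. It gives infinitely many Stein diffeomorphism types when $H_2(U)\neq0$ or $U$ is not aspherical, and uncountably many when $H_2(U)$ has infinite rank~\cite[Theorem~1.2]{G17a}. The second uses gauge theory on periodic ends~\cite{T87,DF}. It gives uncountably many types in $\C^2$, and more generally under hypotheses that place suitable pieces of $U$, or of a covering space, in connected sums of copies of $\blow$; see~\cite[Section~7]{G17a} and~\cite{G23}. Definiteness is essential to that method. More recently, S.~Eli, J.~Hom and T.~Lidman~\cite{EHL} used S.~Gadgil's end Floer homology~\cite{Ga} to distinguish countable families of open $4$-manifolds.

We need no hypothesis on homology or on the ambient surface, and we use only the Seiberg--Witten invariants of closed manifolds. To each set $\cP$ of primes we associate a Stein surface $R_\cP$ homeomorphic to $\R^4$. Its mirror contains a certain torus. When larger and larger compact parts of the mirror are embedded in closed manifolds, the effect of a surgery on this torus remains detectable modulo $p$ exactly when $p\notin\cP$. This property survives end sum with any Stein surface whose mirror embeds in a Stein surface. A manifold contains only countably many tori up to isotopy, so continuum many of these end sums are distinct.

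Section~\ref{s:blocks} introduces the compact pieces, called blocks, from which $R_\cP$ is built. Section~\ref{s:twist} constructs a block that depends on an integer, and Section~\ref{s:sw} shows that along a chain of blocks these integers multiply the Seiberg--Witten invariants. Section~\ref{s:R} constructs $R_\cP$, and Section~\ref{s:sums} distinguishes the end sums. Section~\ref{s:smt} proves the SMT and records the sources of the techniques. On a first reading one may accept Proposition~\ref{twist} and go on to Section~\ref{s:sw}, since only its statement is used later.

\section{Blocks and Convex Attachment}\label{s:blocks}

A \emph{block} is a compact $4$-manifold $A$ with disjoint framed knots $\alpha,\beta_1,\dots,\beta_k$ in $\partial A$, such that attaching $2$-handles along $\beta_1,\dots,\beta_k$ gives the $4$-ball $B^4$, with $\alpha$ a $0$-framed unknot. We call $\alpha$ the \emph{foot} and the $\beta_i$ the \emph{tips}. Attaching a $2$-handle along a tip is called \emph{capping} it.

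To \emph{attach} $A$ to a framed knot $\gamma$ in the boundary of a $4$-manifold $Y$, identify tubular neighborhoods of $\alpha$ and $\gamma$ using the framings, compatibly with the orientations of $A$ and $Y$. Equivalently, join $Y$ to $A$ by a $1$-handle and attach a $2$-handle along the framed connected sum $\gamma\#\alpha$. By the definition of a block, attaching $A$ and capping all its tips has the same effect as attaching a $2$-handle along $\gamma$.

The mirror of a block is a block. The \emph{sum} $A\bs A'$ of two blocks is their boundary connected sum, formed at points of the feet. It is a block with foot $\alpha\#\alpha'$, and its tips are those of $A$ and of $A'$. Capping the tips of $A'$ turns it back into $A$.

We call a compact $4$-manifold \emph{convex} if it is equipped with a symplectic form for which its boundary is convex and of contact type. Stein domains are convex. Convexity is preserved by attaching Weinstein handles~\cite{W,CE}. These are $0$-handles, $1$-handles, and $2$-handles attached along Legendrian knots with framing one less than the contact framing.

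For a \emph{framed} Legendrian knot, $\tb$ will denote the contact framing minus the given framing. Stabilization lowers $\tb$ by $1$. For a connected sum across a Weinstein $1$-handle one has the usual formula
\begin{equation}\label{e:sum}
\tb(\gamma\#\gamma')=\tb(\gamma)+\tb(\gamma')+1 .
\end{equation}

\begin{lemma}[Convex Attachment]\label{attach}
Suppose that $Y$ and the block $A$ are convex, and that $\gamma\subset\partial Y$ and the foot $\alpha$ are Legendrian with $\tb(\gamma)+\tb(\alpha)\ge0$. Then the result of attaching $A$ to $\gamma$ is obtained from $Y\sqcup A$ by attaching Weinstein handles. Any given Legendrian knots disjoint from $\gamma\cup\alpha$ survive with the same $\tb$.
\end{lemma}

\begin{proof}
By \eqref{e:sum}, $\tb(\gamma\#\alpha)\ge1$. Stabilize until it equals $1$. The Weinstein framing is then the required one. Both handles can be taken thin.
\end{proof}

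The simplest block is the \emph{kink} $K$. It is a $2$-handle with one positive self-plumbing, with its usual framed attaching circle as foot and its framed double point loop as tip. It is diffeomorphic to $S^1\times B^3$. We use three standard facts about it; see~\cite{BG,G98}.

\smallskip
\noindent(K1) The foot of $K$ is null-homotopic in $K$.

\smallskip
\noindent(K2) $K$ is a Stein domain in which the foot has $\tb=1$ and the tip has $\tb=0$. Explicitly, let $L$ be a Legendrian circle $S^1\times\mathrm{point}$ in $\partial(S^1\times B^3)$. The foot is the Legendrian Whitehead double of $L$, and the tip is a Legendrian pushoff of $L$ with its contact framing.

\smallskip
\noindent(K3) In $\ov K\#\blow$, the foot bounds a smoothly embedded disk inducing its framing. Indeed, the core of $\ov K$ has one negative double point. Blowing it up gives an embedded disk with zero algebraic intersection with the exceptional sphere.

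\section{A Block with an Integer Parameter}\label{s:twist}

Let $P$ be the exterior of the figure-eight knot. \emph{Surgery} on an embedded $T^2\times D^2$ with \emph{slope} a primitive class in $H_1(T^2\times\partial D^2)$ means removing it and regluing it so that $\partial D^2$ goes to that class.

\begin{proposition}[Twist Blocks]\label{twist}
There are a compact $4$-manifold $B$, disjoint framed knots $\alpha,\beta\subset\partial B$, an embedded $T^2\times D^2\subset\Int B$, and classes $a,\mu$ forming part of a basis of $H_1(T^2\times\partial D^2)$, with the following properties. For $n\in\Z$, let $G(n)$ be the result of surgery with slope $a+n\mu$.
\begin{enumerate}
\item $G(n)$ is a block with foot $\alpha$ and single tip $\beta$, and it is diffeomorphic to $I\times P$.
\item $\mu$ is null-homologous in $B-\Int(T^2\times D^2)$.
\item In $G(0)$, the foot bounds a smoothly embedded disk inducing its framing.
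\item For some integer $\varepsilon$, the block $G(\varepsilon)$ is convex, with $\alpha$ and $\beta$ Legendrian and $\tb(\alpha)=\tb(\beta)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We build $B$ as a convex manifold containing a Lagrangian torus.

\step{Step 1. The torus bundle.}
Let $M$ be the mapping torus of the automorphism
\[
\begin{pmatrix}2&1\\1&1\end{pmatrix}=\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}
\]
of $\R^2/\Z^2$, whose eigenvalues we write as $e^{\pm\ell}$ with $\ell>0$. In linear coordinates $x,y$ along the eigenlines,
\[
M=\bigl((\R^2/\Z^2)\times\R\bigr)\big/\,(x,y,z)\sim(e^{-\ell}x,\,e^{\ell}y,\,z+\ell).
\]
Let $\mathbf u$ be the first standard basis vector of $\Z^2$, and scale the coordinates so that $x(\mathbf u)=1$ and $y(\mathbf u)=-1$. One eigenline has positive slope and the other has negative slope. Hence the product $xy$ has opposite signs on the two standard basis vectors. So the second one, or its negative, is a vector $\mathbf v$ with $x(\mathbf v)>0$ and $y(\mathbf v)>0$.

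Let $c\subset M$ be the circle $x=y=0$. The functions $z$ and $(e^zx,e^{-z}y)$ identify a tubular neighborhood of $c$ with $c\times D^2$. Let $b$ be the circle $t\mapsto t\mathbf u$ in the fiber $z=0$. It meets $c\times D^2$ in a diameter of one of the disks.

We recall the standard description of the figure-eight knot. Its exterior is $P=M-\Int(c\times D^2)$, and the curves $c\times\{q\}$ are its meridians. Its fiber surface is a plumbing of two Hopf bands, whose cores are the twisting curves of the two factors above. Thus, after being pushed off $c$ within its fiber, $b$ is the core of a Hopf band, and is unknotted in $S^3$.

On $N=I\times M$, with $s$ the coordinate on $I$, put
\[
\lambda=e^z\,dx+s\,e^{-z}\,dy .
\]
Then $(d\lambda)^2=2\,ds\wedge dx\wedge dy\wedge dz$. On $M_\pm=\{\pm1\}\times M$ we have $\lambda\wedge d\lambda=\pm2\,dx\wedge dy\wedge dz$. So $N$ is convex, as observed in~\cite{Ge,Mi}. The form $\lambda$ vanishes on the annulus $I\times c$. This annulus is therefore Lagrangian and tangent to the Liouville field, and its boundary circles $c_\pm\subset M_\pm$ are Legendrian.

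\step{Step 2. Three Legendrian curves.}
For small $\delta>0$, let $\beta\subset M_+$ be the curve $(x,y)=(\delta e^{-z},\delta e^{z})$. It is the pushoff of $c_+$ by the Reeb flow, so it is Legendrian. We give it the contact framing, so that $\tb(\beta)=0$. In the coordinates of Step~1, the Reeb field along $\beta$ is radial. Hence $\beta$ is a $0$-framed meridian of the figure-eight knot. From now on $D^2$ has radius less than $\delta$, so that $\beta$ lies in $\{1\}\times P$.

Frame $b$ by $\partial_z$; the constant field $\mathbf v$ gives the same framing up to homotopy. The copy $b_+\subset M_+$ of $b$ is Legendrian and is disjoint from $\beta$. Since $\partial_z$ lies in the contact planes, $\tb(b_+)=0$.

In $M_-$ we must first move $b$. For a large constant $C$ and $t\in\R/\Z$, put
\[
f(t)=t+\frac{\sin4\pi t}{4\pi},\qquad g(t)=C\sin2\pi t,\qquad
\mathbf v_t=\mathbf v+\frac{\cos2\pi t}{\pi C}\,\mathbf u .
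\]
Since $f'=2\cos^22\pi t$, we have $f'\mathbf u+g'\mathbf v=(2\pi C\cos2\pi t)\,\mathbf v_t$. Both $x(\mathbf v_t)$ and $y(\mathbf v_t)$ are positive, so we may define $h(t)$ by $e^{2h(t)}=y(\mathbf v_t)/x(\mathbf v_t)$. The contact structure on $M_-$ is given by $dy=e^{2z}dx$, so the curve
\[
b_-(t)=\bigl(f(t)\mathbf u+g(t)\mathbf v,\ h(t)\bigr)
\]
is Legendrian. It is smoothly embedded, because $f$ is strictly increasing and $h'\ne0$ at the two zeros of $f'$.

Replacing $(f,g,h)$ by $\bigl((1-r)t+rf,\ rg,\ rh\bigr)$ for $0\le r\le1$ gives an isotopy from $b$ to $b_-$. Each curve of this isotopy meets $c$ only at $t=0$, is not tangent to $c$ there, and is nowhere tangent to $\mathbf v$. So the isotopy extends to an ambient isotopy of $M$ preserving $c$, and it carries the framing of $b$ to the framing of $b_-$ by $\mathbf v$.

Near $b_-$, the field $\mathbf v$ is a contact vector field. A thin annulus with core $b_-$ and transverse to $\mathbf v$ is thus a convex surface. Its dividing set meets $b_-$ where $\lambda(\mathbf v)=0$, that is, at the two points where $\cos2\pi t=0$. Each such point contributes $-\frac12$ to the twisting of the contact planes. Therefore $\tb(b_-)=-1$. (These two points are the cusps of the front of $b_-$, which has no crossings.)

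\step{Step 3. Two Weinstein handles.}
Let $o_\pm$ be the point where $b_\pm$ crosses $c_\pm$. There the contact plane is spanned by $\partial_z$ and the tangent vector $b_\pm'$, and
\[
d\lambda(\partial_z,b'_\pm)=2e^z\,dx(b'_\pm)>0 .
\]
So each of the two points has a Darboux chart, with contact form $dw+\frac12(q\,dp-p\,dq)$, in which $c_\pm$ is the oriented $q$-axis and $b_\pm$ is the oriented $p$-axis. To find it, straighten the Lagrangian projections of the two curves by an area-preserving map, and lift this map.

Use these charts to attach a thin Weinstein $1$-handle at $o_\pm$. The standard handle lies in $\R^2\times\R^2_{q,p}$, with its core in the first factor. The products of the core with the $q$-axis and with the $p$-axis give two Lagrangian bands, which meet only along the core. In the new boundary they produce disjoint Legendrian connected sums $c_+\#c_-$ and
\[
\alpha=b_+\#b_- .
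\]
Give $\alpha$ the connected sum framing. By \eqref{e:sum}, $\tb(\alpha)=0-1+1=0$.

The first band matches the orientations of $c_+$ and $c_-$, so its union with $I\times c$ is a punctured torus. Attach a thin Weinstein $2$-handle along the boundary $c_+\#c_-$ of this surface. The result is the convex manifold $B$. The core of the $2$-handle completes the punctured torus to a Lagrangian torus $T\subset\Int B$.

\step{Step 4. A smooth model for $B$.}
The ambient isotopy of Step~2, run in the $s$ direction, defines a diffeomorphism of $N$ that preserves $I\times c$ and is the identity on $M_+$. Using it, we may regard $b_\pm$ as $\{\pm1\}\times b$.

The manifold $B$ is the union of $N$ and a tubular neighborhood of $T$. Write $T=S^1\times c$ with $S^1=I\cup J$, where $J\times\{z=0\}$ is the core of the $1$-handle. The normal bundle of $T$ is trivialized over $I\times c$ by Step~1. The second band extends this trivialization along the core of the $1$-handle, since it matches the orientations of $b_+$ and $b_-$. What remains of $T$ is a $2$-cell. A Lagrangian torus has normal Euler number zero, so the trivialization extends over this cell too. Up to rounding corners, we obtain
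\[
B=(I\times P)\cup(S^1\times c\times D^2),
\]
the two pieces being glued along $I\times c\times\partial D^2$.

Let $b^\circ$ be the arc $b\cap P$, with endpoints $q_1,q_2\in\partial D^2$. Then $\alpha$ consists of the two arcs $\{\pm1\}\times b^\circ$ and the two arcs $J\times\{z=0\}\times\{q_i\}$. It lies in the level $z=0$. Its framing is given by the direction of increasing $z$, since this is so on $b_\pm$ and this direction is constant along the band.

Let $a$ and $\mu$ be the classes of the factors $S^1$ and $\partial D^2$. Then $\mu$ bounds the fiber surface of $P$, which proves~(2).

\step{Step 5. The surgeries.}
To form $G(n)$, we replace the factor $S^1\times D^2$ of the second piece by a solid torus in which $a+n\mu$ bounds a disk. The core $\mu$ of the annulus $I\times\partial D^2$ is a longitude of this solid torus. So the new piece is just a collar added to $I\times P$ along $I\times\partial P$. This gives a diffeomorphism $G(n)\cong I\times P$ that is the identity near $\beta$.

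For $n=0$, the circles $S^1\times\{q_i\}$ bound disjoint meridian disks of the new solid torus. Together with $I\times b^\circ$, these form a disk bounded by $\alpha$. It lies in the level $z=0$, so it induces the framing of $\alpha$. This proves~(3). Under $G(0)\cong I\times P$, the disk corresponds to $I\times b^\circ$.

Push $\beta$ into $I\times\partial P$, to a curve $\{0\}\times c\times\{q\}$ with $q\ne q_1,q_2$. We see that capping $\beta$ turns $I\times P$ into $I\times P'$, where $P'$ is $P$ with a $3$-dimensional $2$-handle attached along a meridian. Since $P'$ is a $3$-ball, capping $\beta$ turns every $G(n)$ into $B^4$.

The arc $b^\circ$ is unknotted in $P'$. Indeed, closing it up by the arc of $\partial D^2$ that avoids $q$ gives the unknotted curve of Step~1. So for $n=0$, the knot $\alpha=\partial(I\times b^\circ)$ is a $0$-framed unknot in $\partial B^4$. The surgery does not affect the boundary, so the same holds for every $n$. This proves~(1).

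Finally, the Lagrangian pushoff of the factor $S^1$ of $T$ has class $a+k\mu$ for some integer $k$. Surgery with slope $(a+k\mu)+\mu$ is a Luttinger surgery, and so produces a symplectic form that agrees with the old one away from $T$~\cite{Lu,ADK}. This proves~(4), with $\varepsilon=k+1$.
\end{proof}

\section{Seiberg--Witten Invariants of Chains}\label{s:sw}

For a closed $4$-manifold $Z$ with $b^+(Z)>1$, let $d(Z)\ge0$ be the greatest common divisor of the integer Seiberg--Witten invariants of all its spin$^c$ structures. Thus $d(Z)=0$ exactly when they all vanish. We use four known results.

\smallskip
\noindent(SW1) If $Z$ is symplectic, then $d(Z)=1$~\cite{T94}.

\smallskip
\noindent(SW2) $d(Z\#\blow)=d(Z)$, by the blowup formula~\cite{FS}.

\smallskip
\noindent(SW3) If $Z$ contains a smoothly embedded sphere of square zero whose homology class has infinite order, then $d(Z)=0$~\cite{FS}.

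\smallskip
\noindent(SW4) Let $E$ be a compact $4$-manifold with $\partial E=T^3$ and $b^+(E)>1$, and let $\mathfrak s$ be a spin$^c$ structure on $E$ with $c_1(\mathfrak s)|_{\partial E}=0$. Close up $E$ by gluing in $T^2\times D^2$ with slope $\gamma$, and add up the invariants of all the spin$^c$ structures extending $\mathfrak s$. Up to sign, this sum is the value at $\gamma$ of a homomorphism $H_1(T^3)\to\Z$ depending only on $(E,\mathfrak s)$~\cite{MMS}.

\begin{lemma}[Linearity]\label{linear}
Suppose a twist block is embedded in a closed $4$-manifold with $b^+>1$. Let $Z(n)$ be the result of replacing it by $G(n)$. Then $b^+(Z(n))$ is independent of $n$, and the following hold.
\begin{enumerate}
\item If $p$ is prime and $n\equiv n' \pmod p$, then $p\mid d(Z(n))$ if and only if $p\mid d(Z(n'))$.
\item If $d(Z(0))=0$, then $d(Z(n))=|n|\,d(Z(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
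Let $E$ be the common exterior of the surgery tori. By Proposition~\ref{twist}(2), the group $H_1(Z(n))=H_1(E)/\langle a+n\mu\rangle$ is independent of $n$. So are the Euler characteristic and the signature, and hence so is $b^+$.

The core torus is null-homologous in $Z(n)$, because $H_2(I\times P)=0$. It follows that $b^+(E)=b^+(Z(n))$, and that every spin$^c$ structure on $Z(n)$ has $c_1=0$ on $T^2\times D^2$. It also follows that $H^2(Z(n))\to H^2(E)$ is injective, since its kernel is generated by the dual of the core torus. So restriction is a bijection from the spin$^c$ structures on $Z(n)$ to those on $E$ with $c_1|_{\partial E}=0$.

By (SW4), there are then integers $u_{\mathfrak s},v_{\mathfrak s}$ such that $d(Z(n))=\gcd_{\mathfrak s}(u_{\mathfrak s}+nv_{\mathfrak s})$ for all $n$. Both claims follow.
\end{proof}

Define the \emph{chain}
\[
V(n_1,\dots,n_j)=G(n_1)\cup K\cup G(n_2)\cup K\cup\dots\cup K\cup G(n_j),
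\]
in which each block is attached to the tip of the preceding one. The foot of $G(n_1)$ remains in the boundary. If one chain of length $j$ lies in a closed manifold, then surgeries on its $j$ tori produce closed manifolds $Z(n_1,\dots,n_j)$ containing all the others.

\begin{lemma}[Screening]\label{screen}
If $n_i=0$ for some $i\ge2$, then the diffeomorphism type of $Z(n_1,\dots,n_j)$ does not depend on $n_1$.
\end{lemma}

\begin{proof}
By Proposition~\ref{twist}(3), the block $G(n_i)$ contains a $2$-handle capping the preceding tip. The union of this handle with all the preceding blocks is a smooth $4$-ball, for every value of $n_1$. So changing $n_1$ replaces one $4$-ball by another. By Cerf's theorem that diffeomorphisms of $S^3$ extend over $B^4$, this does not change the manifold.
\end{proof}

\begin{theorem}[Product Formula]\label{product}
Let $Y$ be a Stein domain and let $j\ge1$. The boundary connected sums $Y\bs V(n_1,\dots,n_j)$ embed in closed manifolds $Z(n_1,\dots,n_j)$ with $b^+>1$, related to each other by the surgeries above, such that
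\[
d\bigl(Z(n_1,\dots,n_j)\bigr)=|n_1n_2\cdots n_j| .
\]
\end{theorem}

\begin{proof}
After a boundary connected sum with another Stein domain, we may assume $b^+(Y)>1$. By Proposition~\ref{twist}(4), (K2) and Lemma~\ref{attach}, the manifold $Y\bs V(\varepsilon,\dots,\varepsilon)$ is convex, and the foot $\alpha$ of its first block has $\tb=0$.

Attach Weinstein $2$-handles along $\alpha$, with framing $-1$, and along three small unlinked meridians of $\alpha$, each with framing $-2$. The result is convex, so it embeds in a closed symplectic manifold~\cite{EH,E04}. Call this manifold $Z(\varepsilon,\dots,\varepsilon)$, and obtain the others from it by surgery. They all have $b^+>1$.

\begin{assertion}\label{zero}
If some $n_i$ is zero, then $d(Z(n_1,\dots,n_j))=0$.
\end{assertion}

\noindent\emph{Proof of Assertion~\ref{zero}.}
By Lemma~\ref{screen} we may assume $n_1=0$. The disk of Proposition~\ref{twist}(3) and the core of the handle on $\alpha$ form a sphere of square $-1$. The meridians give three disjoint spheres of square $-2$, each meeting it transversely in one point.

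Blow down the first sphere. Suitably oriented, the other three become spheres $S_1,S_2,S_3$ of square $-1$, any two of which meet once positively. Smoothing the intersection of $S_1$ and $S_2$ gives an embedded sphere of square $0$. Its intersection number with $S_3$ is $2$, so its class has infinite order. Now (SW3) and (SW2) prove the assertion.

\smallskip
By the assertion, Lemma~\ref{linear}(2) applies to each variable in turn. Thus
\[
d(Z(n_1,\dots,n_j))=|n_1\cdots n_j|\;d(Z(1,\dots,1)).
\]
By (SW1), the left side is $1$ when every $n_i$ equals $\varepsilon$. Hence $d(Z(1,\dots,1))=1$, and incidentally $\varepsilon=\pm1$.
\end{proof}

\section{Stein Smoothings of $\R^4$ Indexed by Sets of Primes}\label{s:R}

The chains above were shown to be convex only for one choice of the integers. To obtain Stein surfaces for all choices, we reverse the orientation of a chain and add extra kinks. In the original orientation the extra kinks are negative, and they can be removed by blowing up.

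We use Eliashberg's theorem in the following form~\cite{E90,G98,CE}. Suppose $W_1$ is a Stein domain and each $W_{m+1}$ is obtained from $W_m$ by attaching finitely many Weinstein handles. Then the open manifold exhausted by the $W_m$ admits a Stein structure.

The blocks $\ov K$ and $\ov{G(n)}$ are diffeomorphic to Stein domains, preserving orientation. For $\ov K\cong S^1\times B^3$ this is clear. The manifold $I\times P$, with either orientation, is a bundle over an annulus with fiber a punctured torus. It is thus an allowable Lefschetz fibration, with no critical points, over a surface with nonempty boundary. Every such fibration is a Stein domain~\cite{BV}.

Enumerate the primes as $p_2,p_3,\dots$. Given a set $\cP$ of primes, put $n_1=1$, and for $j\ge2$ put
\[
n_j=\begin{cases}p_j&\text{if }p_j\in\cP,\\ 1&\text{otherwise.}\end{cases}
\]
Let $A_1,A_2,A_3,\dots$ be the sequence of blocks $\ov{G(n_1)},\ \ov K,\ \ov{G(n_2)},\ \ov K,\ \dots$.

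We construct Stein domains $W_1\subset W_2\subset\cdots$. Each has finitely many tips, one of which is called the \emph{main tip}. Start with $W_1=A_1$. To form $W_{m+1}$ from $W_m$, choose $r\ge1$ and write $rK$ for the sum of $r$ kinks. Attach $A_{m+1}\bs rK$ to the main tip, and attach $rK$ to every other tip. The tips of $W_{m+1}$ are those of the new blocks, and the main one is that of $A_{m+1}$.

The integer $r$ is chosen as follows. Make the tips of $W_m$ and the foot of $A_{m+1}$ Legendrian in any way. By \eqref{e:sum} and (K2), each summand $K$ raises the $\tb$ of a foot by $2$. So for large $r$, Lemma~\ref{attach} shows that $W_{m+1}$ is obtained from $W_m$ by Weinstein handles, counting those that make up the new blocks. Fix such an $r$.

Define
\[
R_\cP=\Int\bigcup_m W_m .
\]
By Eliashberg's theorem, $R_\cP$ admits a Stein structure.

A \emph{flange} in an open $4$-manifold is a smooth submanifold that is a closed subset and is diffeomorphic to the closed half-space $\R^4_+$; compare~\cite{CKS}.

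\begin{lemma}\label{R4}
$R_\cP$ is homeomorphic to $\R^4$. It embeds smoothly in $\R^4$, with image containing a standard closed half-space.
\end{lemma}

\begin{proof}
By induction, capping all the tips of $W_m$ gives $B^4$. These identifications can be chosen to extend one another on the $W_m$, since each new block lies in the $2$-handle that it replaces. They define an embedding $R_\cP\subset\Int B^4$. Take a small half-ball at a point of $\partial W_1$ away from the foot and the tip. Its intersection with $\Int B^4$ is the required half-space.

Since $W_m$ is the exterior of disjoint proper disks in $B^4$, it has no homology above degree $1$, and $\pi_1(W_m)$ is normally generated by the tips. When $m$ is odd, all the blocks attached to $W_m$ are sums of copies of $K$ and $\ov K$. By (K1), the tips of $W_m$ are null-homotopic in these blocks. Hence $R_\cP$ is contractible.

Let $W_k^-$ be $W_k$ minus an open boundary collar. Every compact subset of $R_\cP$ lies in a set of this form. For $m\ge k$, capping the tips of $W_m-\Int W_k^-$ gives a collar of $\partial W_k$ with $2$-handles attached to its tips. Upside down, this is a collar of $S^3$ with $2$-handles attached, so it is simply connected. Thus $\pi_1(W_m-\Int W_k^-)$ is normally generated by the tips of $W_m$. For odd $m$ these die at the next stage, so $R_\cP-W_k^-$ is simply connected.

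A contractible open $4$-manifold that is simply connected at infinity is homeomorphic to $\R^4$~\cite{F}.
\end{proof}

We always give $R_\cP$ the flange found in this proof.

\begin{lemma}[Comparison with Chains]\label{compare}
For each $j$ there are an integer $k\ge0$ and embeddings
\[
\ov{W_{2j-1}}\subset V(n_1,\dots,n_j)
\qquad\text{and}\qquad
V(n_1,\dots,n_j)\subset\ov{W_{2j-1}}\,\#\,k\blow ,
\]
both of which are the identity on the first block $G(1)$.
\end{lemma}

\begin{proof}
The mirror $\ov{W_{2j-1}}$ consists of the blocks of the chain, summed with extra copies of $\ov K$, together with further blocks built on the tips of these extra copies.

Cap every tip of $\ov{W_{2j-1}}$ except the main one. The blocks built on the tip of each extra $\ov K$ then become a $2$-handle capping that tip. So the extra summands disappear and the chain remains. This gives the first embedding.

For the second, discard the further blocks and blow up each extra $\ov K$ once. By (K3), each $\ov K\#\blow$ contains a $2$-handle with the same framed foot. Keep only this $2$-handle. Summing with a $2$-handle does not change a block, so again the chain remains.
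\end{proof}

\section{Primes Distinguish the End Sums}\label{s:sums}

The \emph{end sum} $X\bs X'$ of two open $4$-manifolds with flanges is formed by removing the interiors of the flanges and gluing the resulting boundaries; see~\cite{CKS,CG}.

In this section $X$ is a Stein surface. Fix an exhausting plurisubharmonic Morse function on $X$, and take as flange a tubular neighborhood of a gradient line going to infinity. Put
\[
X_\cP=X\bs R_\cP .
\]
Let $i:X\to X_\cP$ be the smooth embedding obtained by isotoping $X$ onto the complement of its flange.

\begin{lemma}\label{endsum}
\begin{enumerate}
\item The map $i$ is topologically isotopic to a homeomorphism.
\item There is a smooth embedding $\rho:X_\cP\to X$ such that $\rho\circ i$ is smoothly isotopic to the identity.
\item $X_\cP$ has a Stein structure whose pullback by $i$ is homotopic, as an almost complex structure, to that of $X$.
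\end{enumerate}
\end{lemma}

\begin{proof}
Let $R'$ be $R_\cP$ minus the interior of its flange. J.C.~Cantrell's theorem says that every properly embedded, locally flat $\R^3$ in $\R^4$ is topologically standard; see~\cite{Ca} or~\cite[Theorem~7.3]{CKS}. By this and Lemma~\ref{R4}, $R'$ is homeomorphic to $\R^4_+$. Topologically, attaching $R'$ therefore just adds an open collar, which gives~(1).

By Lemma~\ref{R4} again, $R'$ embeds smoothly in $\R^4_+$, with its boundary going onto the boundary. So it can be placed in the flange that was removed from $X$. This gives~(2).

Statement (3) is the known fact that an end sum of Stein surfaces is Stein, the sum being realized by a Weinstein $1$-handle~\cite{CG}.
\end{proof}

A \emph{marked torus} $\tau$ in a $4$-manifold is an embedding of $T^2\times D^2$ together with a slope. We write $Z^\tau$ for the result of the corresponding surgery on $Z$.

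Let $\tau$ be a marked torus in an open $4$-manifold $\Omega$. Call a prime $p$ \emph{visible} from $(\Omega,\tau)$ if every compact codimension $0$ submanifold of $\Omega$ containing $\tau$ in its interior embeds in some closed manifold $Z$ such that
\begin{equation}\label{e:visible}
b^+(Z)>1,\qquad b^+(Z^\tau)>1,\qquad p\nmid d(Z),\qquad d(Z^\tau)=0 .
\end{equation}
The set of visible primes is invariant under orientation-preserving diffeomorphisms of the pair $(\Omega,\tau)$.

The mirror $\ov{X_\cP}$ contains the surgery torus of its first block $G(1)$. Let $\tau$ be this torus, marked with the slope that turns $G(1)$ into $G(0)$.

\begin{proposition}[Recovering the Primes]\label{recover}
Suppose that $\ov X$ embeds in some Stein surface. Then a prime $p$ is visible from $(\ov{X_\cP},\tau)$ if and only if $p\notin\cP$.
\end{proposition}

\begin{proof}
\emph{Case $p\notin\cP$.} Any compact subset of $\ov{X_\cP}$ lies in a boundary connected sum $\ov F\bs\ov{W_{2j-1}}$, where $F$ is a component of a regular sublevel set in $X$. By hypothesis, $\ov F$ embeds in the interior of a Stein domain $Y$.

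Since $F$ is a connected $2$-handlebody, $\partial F$ is connected. Hence $Y-\Int\ov F$ is connected, and it contains an arc from any given point of $\partial\ov F$ to $\partial Y$. Using such an arc and Lemma~\ref{compare}, we embed $\ov F\bs\ov{W_{2j-1}}$ in $Y\bs V(1,n_2,\dots,n_j)$.

Take $Z=Z(1,n_2,\dots,n_j)$ from Theorem~\ref{product}. Then $d(Z)=n_2\cdots n_j$ is a product of primes in $\cP$, so $p$ does not divide it. Also $Z^\tau=Z(0,n_2,\dots,n_j)$, so $d(Z^\tau)=0$. Thus $p$ is visible.

\smallskip
\emph{Case $p\in\cP$.} Write $p=p_j$, so that $n_j=p$ and $j\ge2$. Removing a boundary collar from $\ov{W_{2j-1}}$ gives a compact copy of it in $\ov{X_\cP}$. Suppose this copy embeds in a manifold $Z$ satisfying \eqref{e:visible}.

By Lemma~\ref{compare}, some blowup of $Z$ contains the chain $V(1,n_2,\dots,n_j)$, with $\tau$ in its first block. Let $Z(u,v)$ be the result of changing the first and last integers of this chain to $u$ and $v$. By (SW2),
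\[
d(Z(1,p))=d(Z)\qquad\text{and}\qquad d(Z(0,p))=d(Z^\tau)=0 .
\]
Lemma~\ref{linear}(1) now gives $p\mid d(Z(0,0))$. By Lemma~\ref{screen}, $Z(0,0)$ is diffeomorphic to $Z(1,0)$. A second use of Lemma~\ref{linear}(1) gives $p\mid d(Z(1,p))=d(Z)$. This contradicts \eqref{e:visible}, so $p$ is not visible.
\end{proof}

\begin{corollary}\label{count}
If $\ov X$ embeds in a Stein surface, then the manifolds $X_\cP$ represent continuum many diffeomorphism types, even when orientations are ignored.
\end{corollary}

\begin{proof}
A $4$-manifold contains only countably many marked tori up to ambient isotopy. Indeed, the space of embeddings of $T^2\times D^2$ is separable, and nearby embeddings are ambiently isotopic. So only countably many sets of visible primes occur in a given manifold, with its two orientations. By Proposition~\ref{recover}, each diffeomorphism type arises from only countably many $\cP$. There are continuum many sets $\cP$.
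\end{proof}

\section{The Stein Multiplicity Theorem}\label{s:smt}

\begin{theorem}[Stein Multiplicity Theorem (=~SMT)]\label{smt}
Let $U$ be a connected open subset of a complex surface, homeomorphic to the interior of a $2$-handlebody. Then there is a family of continuum many open subsets $U_t\subset U$ such that:
\begin{enumerate}
\item each $U_t$ is Stein in the inherited complex structure;
\item $U$ is topologically isotopic to each $U_t$, within $U$;
\item no two of the $U_t$ are diffeomorphic, even reversing orientation;
\item each $U_t$ embeds smoothly in every other by a homotopy equivalence.
\end{enumerate}
\end{theorem}

Every Stein surface is the interior of a $2$-handlebody, and is an open subset of itself. So we obtain the following.

\begin{corollary}
Every Stein surface is homeomorphic, preserving orientation, to continuum many pairwise nondiffeomorphic Stein surfaces. \qed
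\end{corollary}

\begin{remarks}
(1) The hypothesis on $U$ is necessary. The cardinality is also best possible, since there are only continuum many smooth $4$-manifolds.

(2) Suppose $U$ is already Stein and $\ov U$ embeds in a Stein surface. Then one can take $X=U$ in the proof below, and $U$ itself embeds smoothly in each $U_t$. This applies to every domain of holomorphy in $\C^2$, and so gives a proof without periodic ends of~\cite[Theorem~1.5]{G17a}. In general we do not claim that the $U_t$ have the same minimal genera as $U$.
\end{remarks}

The proof uses three results of Gompf. For the third, let $H$ be a $2$-handlebody. Replacing $2$-handles of $H$ by Casson handles and taking the interior gives a \emph{Casson smoothing} of $H$. Each Casson handle embeds in the $2$-handle it replaces, so a Casson smoothing has a \emph{standard embedding} in $\Int H$. Similarly, a \emph{refinement} of a Casson smoothing, made by adding double points to its Casson handles, embeds in the original smoothing.

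\smallskip
\noindent(G1) An open subset of a complex surface that is homeomorphic to the interior of a $2$-handlebody is topologically isotopic to a Stein open subset~\cite[Corollary~1.2]{G23}.

\smallskip
\noindent(G2) An open subset of a complex surface is smoothly isotopic to a Stein open subset if its complex structure is homotopic, through almost complex structures, to a Stein structure~\cite[Theorem~1.1]{G13}.

\smallskip
\noindent(G3) Let $H$ be an oriented $2$-handlebody with a homotopy class of almost complex structures. Every Casson smoothing of $H$ has a refinement that admits a Stein structure in the given class; see~\cite{G98} and~\cite[Lemma~3.2 and Addendum~3.3]{G17a}. Such classes exist for either orientation of $H$.

\smallskip
We also need a familiar consequence of Freedman's work, whose proof we include.

\begin{lemma}\label{casson}
The standard embedding of a Casson smoothing in $\Int H$ is topologically isotopic to a homeomorphism.
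\end{lemma}

\begin{proof}
Each Casson handle $CH$ is homeomorphic to $D^2\times\Int D^2$, relative to its attaching region~\cite{F}. Using these homeomorphisms, regard the standard embedding as a self-embedding $e$ of $\Int H$ that is the identity on the $0$- and $1$-handles. We must isotope $e$ to the identity.

Let $h\supset CH$ be a $2$-handle, and let $D\subset CH$ be the image of its core. By compactness, $D$ lies in a finite subtower of $CH$, and $h$ is obtained from this tower by attaching $2$-handles. So $\pi_1(CH-D)\cong\Z$ maps onto $\pi_1(h-D)$, and the latter group is $\Z$.

Hence the locally flat disk $D$ is ambiently isotopic to the core of $h$, relative to $\partial h$~\cite{FQ,CP}. By uniqueness of normal bundles~\cite[Section~9.3]{FQ}, we may then assume that $e$ is the identity near the core. Do this in every $2$-handle. Then $e$ is the identity on a neighborhood of the core $2$-complex of $H$.

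There is an isotopy $\sigma_t$ of embeddings of $\Int H$ in itself, with $\sigma_0$ the identity and with $\sigma_1$ mapping into this neighborhood. So $e$ is isotopic to $e\circ\sigma_1=\sigma_1$, and thence to the identity.
\end{proof}

\begin{proof}[Proof of the SMT (Theorem~\ref{smt})]
We regard $U$ itself as the ambient complex surface. By (G1), we may assume that $U$ is Stein. It is then diffeomorphic to the interior of a $2$-handlebody $H$.

Apply (G3) first to $\ov H$. This gives a Casson smoothing $X'$ of $H$ whose mirror admits a Stein structure. Apply (G3) again, now to $H$ with the complex structure of $U$. This gives a refinement $X$ of $X'$ with a Stein structure homotopic to the structure induced by the standard embedding $e:X\to U$. Since $\ov X$ embeds in $\ov{X'}$, Corollary~\ref{count} applies to $X$.

For each set $\cP$ of primes, consider the smooth embedding
\[
e\circ\rho:X_\cP\longrightarrow U,
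\]
with $\rho$ as in Lemma~\ref{endsum}. By parts (1) and (2) of that lemma, $\rho$ is topologically isotopic to a homeomorphism. By Lemma~\ref{casson}, so is $e$. Hence $U$ is topologically isotopic to the image of $e\circ\rho$.

The manifold $X_\cP$ now has two complex structures, one induced from $U$ and the Stein structure of Lemma~\ref{endsum}(3). The pullback of each by $i$ is homotopic to the Stein structure of $X$. Since $i$ is a homotopy equivalence, the two are homotopic as almost complex structures. By (G2), the image of $e\circ\rho$ is therefore smoothly isotopic to a Stein open subset $U_\cP\subset U$, which is diffeomorphic to $X_\cP$.

Every $U_\cP$ satisfies (1) and (2). By Corollary~\ref{count}, we can select continuum many that satisfy (3). The embeddings required in (4) are the composites $X_\cP\to X\to X_{\cP'}$ of $\rho$ and $i$.
\end{proof}

We end with the sources of the ideas used above.

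\smallskip
\noindent(1) The manifold $I\times P$ and its torus twist underlie Gompf's infinite order corks~\cite{G17b}. Y.~Teng~\cite{Te} has shown that the simplest of these corks is Stein. For our purpose a Stein structure alone is not enough. We need the equality $\tb(\alpha)=0$ for a framed knot $\alpha$ that bounds a disk after twisting.

\smallskip
\noindent(2) The form $\lambda$ of Section~\ref{s:twist} is due to H.~Geiges~\cite{Ge} and Y.~Mitsumatsu~\cite{Mi}. Combining a Luttinger surgery with (SW4) to vary Seiberg--Witten invariants is the method of R.~Fintushel, B.D.~Park and R.J.~Stern~\cite{FPS}.

\smallskip
\noindent(3) The different behavior of positive and negative kinks under blowup was exploited by \v Z.~Bi\v zaca and Gompf~\cite{BG}. Refining Casson handles so as to suit both orientations, and end summing with a Stein exotic $\R^4$, are devices of Gompf~\cite{G17a}.

\smallskip
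\noindent(4) Distinguishing manifolds relative to a compact subset, and then using countability, goes back to S.~DeMichelis and Freedman~\cite{DF}. Asking whether a Floer-theoretic class survives to infinity is Gadgil's idea~\cite{Ga}, developed in~\cite{EHL}. Our visible primes ask a similar question modulo each prime separately.

\end{document}
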